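\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{Thm}[subsubsection]{Theorem}
\newtheorem{Pp}[subsubsection]{Proposition}
\newtheorem{Lm}[subsubsection]{Lemma}
\newtheorem{Rem}[subsubsection]{Remark}

\newcommand{\on}{\operatorname}
\newcommand{\cB}{{\mathcal B}}\newcommand{\cE}{{\mathcal E}}
\newcommand{\cF}{{\mathcal F}}\newcommand{\cG}{{\mathcal G}}
\newcommand{\cH}{{\mathcal H}}\newcommand{\cI}{{\mathcal I}}
\newcommand{\cJ}{{\mathcal J}}\newcommand{\cK}{{\mathcal K}}
\newcommand{\cL}{{\mathcal L}}\newcommand{\cM}{{\mathcal M}}
\newcommand{\cO}{{\mathcal O}}\newcommand{\cR}{{\mathcal R}}
\newcommand{\cS}{{\mathcal S}}\newcommand{\cU}{{\mathcal U}}
\newcommand{\cV}{{\mathcal V}}\newcommand{\cW}{{\mathcal W}}
\newcommand{\gp}{\mathfrak p}\newcommand{\gq}{\mathfrak q}
\newcommand{\fg}{\mathfrak g}\newcommand{\so}{\mathfrak{so}}
\newcommand{\ZZ}{{\mathbb Z}}\newcommand{\PP}{{\mathbb P}}
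\newcommand{\DD}{{\mathbb D}}\newcommand{\Gm}{{\mathbb G}_m}
\newcommand{\Qlb}{\bar{\mathbb Q}_\ell}
\newcommand{\wt}{\widetilde}
\newcommand{\iso}{\,\widetilde\to\,}
\newcommand{\Bun}{\on{Bun}}\newcommand{\Bunt}{\wt{\on{Bun}}}
\newcommand{\Pic}{\on{Pic}}\newcommand{\RCov}{\on{RCov}}
\newcommand{\Aut}{\on{Aut}}\newcommand{\WP}{\on{WP}}
\newcommand{\Wh}{\on{Wh}}\newcommand{\Cl}{\on{Cl}}
\newcommand{\Four}{\on{Four}}\newcommand{\Rep}{\on{Rep}}
\newcommand{\Hom}{\on{Hom}}\newcommand{\End}{\on{End}}
\newcommand{\Ext}{\on{Ext}}\newcommand{\END}{{\mathcal E}nd}
\newcommand{\HOM}{{\mathcal H}om}
\newcommand{\RG}{\on{R\Gamma}}\newcommand{\D}{\on{D}}
\renewcommand{\H}{\on{H}}\renewcommand{\div}{\on{div}}
\newcommand{\SL}{\on{SL}}\newcommand{\GL}{\on{GL}}
\newcommand{\PGL}{\on{PGL}}\newcommand{\SO}{\on{SO}}
\newcommand{\id}{\on{id}}\newcommand{\pr}{\on{pr}}
\newcommand{\dimrel}{\on{dim.rel}}
\newcommand{\ssec}{\subsection}\newcommand{\sssec}{\subsubsection}

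\begin{document}

\title{Spinors and the geometric Shimura--Waldspurger correspondence}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $E$ be an irreducible $\SL_2$-local system on a smooth projective curve in odd characteristic. We prove Lysenko's conjecture on the theta-lift of $\Aut_E$ from $\PGL_2$ to the metaplectic group $\wt\SL_2$. The lift is a spinor module tensored with a sum of two irreducible perverse sheaves, and this sum is an $E$-Hecke eigensheaf. Its Whittaker coefficients are square roots of the geometric central $L$-values of the quadratic twists of $E$. The starting point is a refinement of the geometric Waldspurger formula for ramified coverings, which describes the period itself and not only its square.
\end{abstract}

\maketitle

\section{Introduction and main results}

\sssec{} Let $E$ be an irreducible rank two local system on a curve $X$, and $\Aut_E$ the corresponding automorphic sheaf. In \cite{Ly2, Ly4} Lysenko computed the tensor square of the period of $\Aut_E$ along a double covering of $X$, geometrizing Waldspurger's formula \cite{W}. For $\det E$ trivial he deduced the tensor square of the generic Whittaker coefficients of the theta-lift of $\Aut_E$ to $\wt\SL_2$. He conjectured that this lift is a multiple of a Hecke eigensheaf with two irreducible perverse constituents, whose Whittaker coefficients are square roots of central $L$-values \cite[Conjectures~1.2.4 and 1.2.11]{Ly4}.

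We identify the period with a spinor module, for one covering (Theorem~\ref{Th_period}) and in families (Theorem~\ref{Th_family}). We then prove the two conjectures for every irreducible $E$. This is Theorem~\ref{Th_main}, our main result.

\sssec{} Ben-Zvi, Sakellaridis and Venkatesh \cite[Section~12.8]{BZSV} conjecture in general that such periods are spinor modules. For strongly tempered spherical varieties of split groups, the Clifford action was constructed by Liu and Wang \cite{LW}. The period along the split torus of $\PGL_2$ is treated by Feng and Wang \cite{FW}. Chen and Wang \cite{CW} prove irreducibility of the Clifford module for the Gross--Prasad period in the de Rham setting, over the neutral component of the irreducible locus. Our Section~\ref{Sect_Clifford} adapts the idea of \cite{LW} to a ramified, varying torus, and the dimension of the period is taken from \cite{Ly4}.

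On the metaplectic side, the square roots of $L$-values were constructed in \cite{Ly3} for decomposable $E$, by means of Eisenstein series. For recent general results in the metaplectic theory, not used here, see \cite{Bo, Pa}. To our knowledge, Theorem~\ref{Th_main} is the first construction of irreducible perverse eigensheaves on $\wt\SL_2$ for irreducible $E$.

\sssec{General notation} We work over an algebraically closed field $k$ of characteristic $p>2$, with $\Qlb$-sheaves for $\ell\ne p$, and ignore Tate twists. The curve $X$ is smooth, projective and connected, with canonical bundle $\Omega$. Its genus $g$ is at least $2$, since otherwise $E$ does not exist. Derived categories, Verdier duality $\DD$ and the Fourier transform $\Four_\psi$ are as in \cite{Ly4}. For a rank one local system $\cJ$ on a curve, $A\cJ$ is the associated character sheaf on the Picard stack. The letter $d$ always denotes an even integer.

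Let $V$ be a vector space or a local system of even positive rank with a nondegenerate symmetric form $b$. Write $\Cl(V)$ for the $\ZZ/2\ZZ$-graded Clifford algebra, with $v^2=b(v,v)$. Antisymmetrization identifies it with $\wedge^\bullet V$. A \emph{spinor module} is a graded module $S$ with $\Cl(V)\iso\End(S)$. Its graded pieces are the half-spin representations.

\ssec{Geometric Waldspurger periods}

\sssec{} Let $\phi:Y\to X$ be a smooth connected double covering with involution $\sigma$ and reduced branch divisor $D$ of degree $d\ge 0$. Let $\cJ$ be a rank one local system on $Y$ whose norm $N(\cJ)$ is identified with $\det E$. Set $P=\Pic Y/\Pic X$; this is the stack $\Bun_{U_\phi}$ of \cite{Ly4}, and it has two connected components. Let $\phi_1:\Pic Y\to\Bun_2$ be the map $\cB\mapsto\phi_*\cB$. The complex
$$
A\cJ^{-1}\otimes\phi_1^*\Aut_E[d/2-3g+3]
$$
descends to a complex $\cK$ on $P$. The Waldspurger period is $\WP(\Aut_E,\cJ)=\RG_c(P,\cK)$, graded by the components of $P$. By \cite[Theorem~1.1.6]{Ly4}, up to tensoring by a line,
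\begin{equation}
\label{eq_Lysenko}
\WP(\Aut_E,\cJ)^{\otimes 2}\iso \mathop{\oplus}_{r\ge 0}\RG(Y^{(r)},(\cJ\otimes\phi^*E^*)^{(r)})[r].
\end{equation}

Set $\cL=\cJ^{-1}\otimes\phi^*E$ and $V=\H^1(Y,\cL)$. The exterior product on $E$ gives a pairing $\omega:\cL\otimes\sigma^*\cL\to\Qlb$. The form $b(v,v')=\int_Y\omega(v\cup\sigma^*v')$ on $V$ is symmetric and nondegenerate.

\begin{Thm}
\label{Th_period}
For all $E,\phi,\cJ$ as above, $\WP(\Aut_E,\cJ)$ lies in degree zero, and the Hecke property of $\Aut_E$ induces an isomorphism of $\ZZ/2\ZZ$-graded algebras
$$
\Cl(V)\iso\End(\WP(\Aut_E,\cJ)).
$$
In particular, the periods over the two components of $P$ are the two half-spin representations.
\end{Thm}

The last assertion was anticipated in \cite[Remark~1.1.7]{Ly4}.

\ssec{Quantum geometric Langlands for $\wt\SL_2$}

\sssec{} Let $\Bun_G$ classify rank two bundles $M$ with $\det M\iso\Omega$. Let $\Bunt_G$ classify in addition a line $\cB$ with $\cB^2\iso\det\RG(X,M)$. The category $\D_-(\Bunt_G)$ of \emph{genuine} complexes consists of those on which $-1\in\Aut(\cB)$ acts by $-1$. It is graded by the 2-automorphism $\bar\epsilon$ which is $-1$ on $M$ and $1$ on $\cB$. By \cite{Ly1}, $\Rep(\SL_2)$ acts on it by Hecke functors. We write
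$$
\H_G:\D_-(\Bunt_G)\to\D_-(X\times\Bunt_G)
$$
for the functor attached to the standard representation, with no shift along $X$. Let $H=\PGL_2=\SO_3$, and let $F_G$ be the theta-lifting functor from $\Bun_H$ to $\Bunt_G$ of \cite[Section~0.3.2]{Ly3}.

\sssec{} For $\cE\in\Bun_1$ let $\Ext_\cE$ be the stack of extensions
\begin{equation}
\label{eq_ext}
0\to\cE\otimes\Omega\to M\to\cE^{-1}\to 0 .
\end{equation}
As $\cE$ varies, these form the stack $\Bun_B$. Taking $\cB=\det\RG(X,\cE\otimes\Omega)$ gives a map $\tilde\nu_B:\Bun_B\to\Bunt_G$. The generalized vector bundle over $\Bun_1$ dual to $\Bun_B$ is the stack $\cS_B$ of pairs $(\cE,s_2:\cE^2\to\cO)$. Let $\Bun_B^d$ and $\cS_B^d$ be the parts where $\deg\cE=-d/2$. For a genuine complex $\cG$ set
$$
\Wh(\cG)=\Four_\psi\tilde\nu_B^*\cG[3-3g]\in\D(\cS_B).
$$
This is the normalization of \cite{Ly4}. The stalk of $\Wh(\cG)$ at $(\cE,s_2)\in\cS^d_B$ is
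\begin{equation}
\label{eq_stalk}
\RG_c(\Ext_\cE,\ \tilde\nu_B^*\cG\otimes s_2^*\cL_\psi)[d-4g+4].
\end{equation}

A point of $\cS_B$ defines the spectral curve $Y=\on{Spec}(\cO\oplus\cE)$ over $X$. Let $\cE_0$ be the anti-invariant part of the direct image of $\Qlb$ from the universal spectral curve to $X\times\cS_B$. It is a rank one local system on the locus $s_2(x)\ne0$, extended by zero. Let $\RCov^d\subset\cS_B^d$ be the open substack where $s_2\neq 0$ and $\div(s_2)$ is reduced. It classifies smooth double coverings, including the split one when $d=0$.

\sssec{} Now let $E$ be an irreducible $\SL_2$-local system, and view $\Aut_E$ as a perverse sheaf on $\Bun_H$. Let $\cV$ be the local system on $\RCov^d$ with fibre $\H^1(Y,\phi^*E)$. The involution $\sigma$ splits it into an orthogonal sum $\cV^+\oplus\cV^-$. Here $\cV^+$ is constant with fibre $\H^1(X,E)$, and $\cV^-$ has fibre $\H^1(X,E\otimes\cE_0)$ of dimension $4g-4+2d$. The central $L$-values of \cite{Ly4} are
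$$
CL_E(X)=\wedge^\bullet\H^1(X,E),\qquad CL^d_E=\wedge^\bullet\cV^- .
$$
Let $\cF^d_E$ be the restriction of $\Wh(F_G(\Aut_E))$ to $\RCov^d$. It is graded by the two components of $\Bun_H$.

\begin{Thm}
\label{Th_family}
For every $d\ge0$, the complex $\cF_E^d$ is a local system, and there is an isomorphism of $\ZZ/2\ZZ$-graded sheaves of algebras $\Cl(\cV)\iso\END(\cF^d_E)$ on $\RCov^d$.
\end{Thm}

Fix a spinor module $SQ_E$ for $\Cl(\H^1(X,E))$. It has dimension $2^{2g-2}$, and $SQ_E^{\otimes2}\iso CL_E(X)$ as graded spaces.

\begin{Thm}
\label{Th_main}
Let $E$ be an irreducible $\SL_2$-local system on $X$.

\smallskip\noindent
i) There are irreducible genuine perverse sheaves $\cF^\pm$ on $\Bunt_G$, on which $\bar\epsilon$ acts by $\pm1$, such that
$$
F_G(\Aut_E)\iso SQ_E\otimes(\cF^+\oplus\cF^-).
$$
Each component of $\Bun_H$ contributes $2^{2g-3}$ copies of $\cF^+\oplus\cF^-$. The sheaves $\cF^\pm$ are Verdier self-dual and cuspidal.

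\smallskip\noindent
ii) One has $\H_G(\cF^\pm)\iso E\boxtimes\cF^\mp$, and $\cF^+\oplus\cF^-$ is an $E$-Hecke eigensheaf.

\smallskip\noindent
iii) For every $d\ge0$, the restriction $\cS^d_E$ of $\Wh(\cF^+\oplus\cF^-)$ to $\RCov^d$ is a self-dual local system and a spinor module for $\Cl(\cV^-)$. Hence
$$
(\cS^d_E)^{\otimes2}\iso CL^d_E .
$$
The fibre of $\cS^0_E$ at the split covering is isomorphic to $SQ_E$.

\smallskip\noindent
iv) For $d>4g-4$, the complex $\Wh(\cF^+\oplus\cF^-)[d]$ on $\cS^d_B$ is the intermediate extension of $\cS^d_E[d]$.
\end{Thm}

\begin{Rem}
i) Parts i) and ii) are Conjecture~1.2.4 of \cite{Ly4}. Part iii) is Conjecture~1.2.11 of \cite{Ly4} for irreducible $E$. We do not treat reducible $E$, and we do not prove the uniqueness of the eigensheaf.

\smallskip\noindent
ii) Theorem~\ref{Th_family} provides the isomorphism of algebras sought in \cite[Conjecture~1.2.13]{Ly4}. It is constructed directly from the Hecke property. We do not compare it with the particular isomorphism of local systems obtained in \cite[Corollary~1.2.9]{Ly4}.
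\end{Rem}

\section{Strategy of the proof and other results}

\ssec{Results that we use}

\sssec{} We write points of $\Bun_H$ as rank two bundles $U$ up to twist. For an irreducible $\SL_2$-local system $E$ put $A=\Aut_E=A^0\oplus A^1$, according to the parity of $\deg U$. Let $\cH$ classify $x\in X$ and $U\subset U'$ with $\div(U'/U)=x$, up to twist. Let $h:\cH\to X\times\Bun_H$ and $h':\cH\to\Bun_H$ send this point to $(x,U)$ and $U'$. We need three facts about $A$.

\smallskip\noindent
(A1) (\cite{Dr, FGV}) Each $A^a$ is an irreducible self-dual perverse sheaf. The sheaf $A$ is cuspidal and vanishes outside an open substack of finite type. There is an isomorphism $\alpha:E\boxtimes A\iso h_*h'^*A[1]$.

\smallskip\noindent
(A2) (\cite[Section~7.9]{FGV}) Pull back $A[r-3g+3]$ to the stack of extensions $0\to L\otimes\Omega\to U\to\cO\to0$ with $\deg L=-r$. Its Fourier transform, on the stack of pairs $(L,L\to\cO)$, is the extension by zero of $E^{(r)}[r]$ from $X^{(r)}$. It is zero for $r<0$.

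\smallskip\noindent
(A3) (\cite[Section~14.4]{AG}) The singular support of $A$ lies in the global nilpotent cone. Consequently \cite[Proposition~8.13]{Sa}, \cite{Ba}, let $f$ be a map from a smooth stack to $\Bun_H$ such that no nonzero nilpotent covector pulls back to zero. Then $f^*A[\dimrel f]$ is Verdier self-dual.

\sssec{} Let $\cM$ classify $U\in\Bun_H$, $\cE\in\Bun_1$ and $s:\cE\to\END_0(U)$. Let $\gq:\cM\to\Bun_H$ be the projection. Let $\gp:\cM\to\cS_B$ be the Hitchin map, defined by $s^2=s_2\cdot\id$, and put $\cM^d=\gp^{-1}(\cS_B^d)$. Set
$$
\cW=\Wh(F_G(A)).
$$
Let $\varepsilon$ be the 2-automorphism of $\cS_B$ which is $-1$ on $\cE$. Besides (\ref{eq_Lysenko}), we take the following from \cite{Ly4}.

\smallskip\noindent
(L1) (Lemma~6.1.2) Over $\cS^d_B$, for any $d$, one has $\cW\iso\gp_!\gq^*A[d/2-2g+2]$. The same holds for each $A^a$.

\smallskip\noindent
(L2) (Lemmas~6.1.5, 6.1.7 and Corollary~1.2.9) The fibre of $\gp$ over a point of $\RCov^d$ is $P=\Pic Y/\Pic X$, and on it $\gq(\cB)=\phi_*\cB$. For $d>0$, $\cF^d_E$ is a self-dual local system.

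\smallskip\noindent
(L3) (Section~1.2.6) If $\bar\epsilon$ acts on $\cG$ by a sign $c$, then $\varepsilon$ acts on $\Wh(\cG)$ by $(-1)^{\chi(\cE\otimes\Omega)}c$.

\ssec{Strategy of the proof of Theorem~\ref{Th_main}}

\sssec{Step 1} The space $\H^1(Y,\phi^*E)$ acts on the period by restriction of the Hecke isomorphism to a section of $h$. The Clifford relation comes from comparing the two small resolutions of a three-dimensional quadratic cone (Section~\ref{Sect_Clifford}).

\sssec{Step 2} It follows that $\cF^d_E$ is the tensor product of $SQ_E$ with a spinor local system for $\cV^-$. For large $d$ the monodromy of $\cV^-$ is large, so the two halves of this spinor local system are irreducible (Section~\ref{Sect_monodromy}).

\sssec{Step 3} In Section~\ref{Sect_Fourier} we prove the following.

\begin{Pp}
\label{Pp_IC}
For $d>4g-4$, the complex $\cW[d]$ on $\cS^d_B$ is the intermediate extension of $\cF^d_E[d]$.
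\end{Pp}

The Hecke property of $A$ gives the support conditions. The cosupport conditions follow by duality, although $\gp$ is not proper: the unstable Higgs bundles contribute zero by cuspidality, and on the stable ones $\gq$ is non-characteristic for $A$.

\sssec{Step 4} Descent from $\Bun_B$ now gives the decomposition of $F_G(A)$. The Hecke property is checked over a dense open substack of $X\times\cS_B^d$ and then extended (Section~\ref{Sect_end}).

\section{The Clifford relation}
\label{Sect_Clifford}

\ssec{The action}

\sssec{} Every rank one local system on $X$ has a square root. Replacing $(E,\cJ)$ by $(E\otimes\mu,\cJ\otimes\phi^*\mu)$ does not change $\cL$, and changes $\cK$ by a constant line. So we may assume that $\det E$ and $N(\cJ)$ are trivial. Then $A\cJ$ descends to $P$, and
$$
\cK=A\cJ^{-1}\otimes\gq^*A[d/2-2g+2].
$$
We also allow $Y=X\sqcup X$ with $\cJ$ trivial. Put $P^a=P\cap\gq^{-1}(\Bun_H^a)$, $W^a=\RG_c(P^a,\cK)$ and $W=W^0\oplus W^1$.

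\begin{Lm}
\label{Lm_dim}
One has $\H^0(Y,\cL)=\H^2(Y,\cL)=0$. The complex $W$ is a vector space of dimension $2^{\dim V/2}$, placed in degree zero.
\end{Lm}
\begin{proof}
A nonzero element of $\H^0(Y,\cL)$ gives a nonzero map $\phi_*\cJ\to E$. As $E$ is irreducible, this is an isomorphism over $X-D$. There $\det\phi_*\cJ\iso N(\cJ)\otimes\cE_0$, so $\cE_0$ is trivial. Then $Y$ is split and $E$ is reducible, a contradiction. Since $\cL^*\iso\sigma^*\cL$, the group $\H^2$ vanishes too.

If $Y$ is connected, (\ref{eq_Lysenko}) now reads $W^{\otimes2}\iso\wedge^\bullet V^*$, and the lemma follows. If $Y$ is split, then $P=\Bun_1$ is the stack of split extensions in (A2). Restriction to the zero section corresponds under the Fourier transform to the direct image with compact support to $\Bun_1$. So
$$
W\iso\mathop{\oplus}_{r\ge0}\RG(X^{(r)},E^{(r)})[r]\iso\wedge^\bullet\H^1(X,E),
$$
while $V=\H^1(X,E)^{\oplus2}$.
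\end{proof}

\sssec{} Let $t:Y\times P\to P$ be the map $(y,\cB)\mapsto\cB(y)$. The inclusion $\phi_*\cB\subset\phi_*(\cB(y))$ defines a section of the base change of $h$ to $Y\times P$. Restrict $\alpha$ to this section and use $t^*A\cJ\iso\cJ\boxtimes A\cJ$. This gives a morphism
$$
\kappa:\cL\boxtimes\cK\to t^*\cK[1].
$$
The map $(y,\cB)\mapsto(y,\cB(y))$ is an automorphism of $Y\times P$. So the direct image of $\kappa$ to $Y$ is a morphism $\cL\otimes W\to\Qlb\otimes W[1]$. Apply $\H^1(Y,\cdot)$ and the trace $\H^2(Y,\Qlb)\to\Qlb$. We obtain a linear map
$$
c:V\to\End(W),
$$
and each $c(v)$ interchanges $W^0$ and $W^1$.

\begin{Pp}
\label{Pp_Clifford}
There is $\lambda\in\Qlb^*$ such that $c(v)^2=\lambda\, b(v,v)$ for all $v\in V$.
\end{Pp}

\ssec{Proof of Proposition~\ref{Pp_Clifford}}

\sssec{} Let $\cH_2$ classify $x_1,x_2\in X$ and $U\subset U''$ with $\div(U''/U)=x_1+x_2$, up to twist. It has projections $h_2:\cH_2\to X^2\times\Bun_H$ and $h_2':\cH_2\to\Bun_H$. For $i=1,2$ let $r_i:\wt\cH_i\to\cH_2$ classify in addition a bundle $U\subset U'\subset U''$ with $\div(U'/U)=x_i$.

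Let $Z\iso X\times\Bun_H$ be the locus where $x_1=x_2$ and $U''=U(x_1)$. It has codimension three. The stack $\wt\cH_i$ is smooth, and $r_i$ is an isomorphism off $Z$ with fibres $\PP^1$ over $Z$. So both $r_i$ are small, and the complexes $r_{i*}\Qlb$ are canonically the same complex $\cI$. It fits into a triangle
$$
\Qlb\to\cI\xrightarrow{\ \tau\ }\Qlb_Z[-2].
$$

Iterating $\alpha$ in the two orders gives two isomorphisms
$$
\beta_1,\beta_2:E\boxtimes E\boxtimes A\iso h_{2*}(\cI\otimes h_2'^*A)[2].
$$
By irreducibility, $\beta_2=\eta_a\beta_1$ over $X^2\times\Bun^a_H$ for some $\eta_a\in\Qlb^*$.

Over the diagonal of $X^2$, the composite of $\beta_1$ with $\tau$ is a map $(E\otimes E)\boxtimes A\to\Qlb\boxtimes A$. It is split surjective. Indeed, over the diagonal $r_1$ resolves a family of quadratic surface cones, so $\tau$ splits by the decomposition theorem. Since $\Hom(E\otimes E,\Qlb)$ is a line, this map equals $\lambda_a\,\omega\otimes\id$ over $\Bun_H^a$, with $\lambda_a\ne0$.

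\sssec{} Let $e:Y^2\times P\to\cH_2$ be given by $\phi_*\cB\subset\phi_*(\cB(y_1+y_2))$. The intermediate bundle $\phi_*(\cB(y_i))$ lifts $e$ to $\wt\cH_i$, and so defines a morphism $u_i:e^*\cI\to\Qlb$. The preimage of $Z$ is the smooth divisor $\Delta=\{y_2=\sigma y_1\}$. Let $\gamma:\Qlb_\Delta[-2]\to\Qlb$ be its Gysin map.

\begin{Lm}
\label{Lm_flop}
There is a constant $m\ne0$ such that $u_1-u_2=m\,\gamma\circ e^*\tau$.
\end{Lm}
\begin{proof}
Both $u_i$ restrict to the identity on $\Qlb$, so their difference factors through $e^*\tau$. By purity, $\Hom(\Qlb_\Delta[-2],\Qlb)=\H^0(\Delta,\Qlb)\,\gamma$. Thus the formula holds with a locally constant function $m$ on $\Delta$. We compute it on a transversal curve. Fix $\cB$ and a point $y_2$ at which $\phi$ is \'etale, and let $y_1$ vary near $\sigma y_2$.

Choose a coordinate $z$ at $\phi(y_2)$, and trivialize $U=\phi_*\cB$ using the two sheets of $Y$, the sheet of $y_1$ first. Near $U(\phi(y_2))$, the bundles $U''$ have the form $(z-\xi)^{-1}U$, where $\xi$ lies in the cone
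$$
C=\{\xi\in\on{Mat}_2\mid\det\xi=0\}.
$$
The two resolutions are
$$
C'=\{(\xi,l)\mid\xi l=0\},\qquad C''=\{(\xi,l)\mid\on{Im}\xi\subset l\},
$$
with $l\in\PP^1$. Our curve is $\xi=\on{diag}(\zeta,0)$. Its lift to $C'$ has $l=\langle e_2\rangle$, and its lift to $C''$ has $l=\langle e_1\rangle$. This model does not depend on the point of $\Delta$, so $m$ is constant. It remains to see that $u_1\ne u_2$ in this model.

Let $\Pi\subset C$ be the plane $\xi e_1=0$. It meets the curve only at $\zeta=0$. On either resolution, the strict transform of $\Pi$ is the only divisorial component of the preimage of $\Pi$. So its class spans $\H^2_\Pi(C,\cI)$. The two classes obtained in this way agree, since they agree off the vertex. In $C'$ the strict transform is $\{l=\langle e_1\rangle\}$, which misses the lifted curve. In $C''$ it is $\{\xi e_1=0\}$, which meets the lifted curve transversally. Hence one of the $u_i$ sends this class to zero, and the other sends it to the class of the point $\zeta=0$ in cohomology with supports.
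\end{proof}

\sssec{} Let $t_2:Y^2\times P\to P$ be the translation by $y_1+y_2$. Applying $\kappa$ first at $y_i$ and then at the other point gives
$$
\kappa_i:\cL\boxtimes\cL\boxtimes\cK\to t_2^*\cK[2].
$$
By base change, $\kappa_i$ is the composite of $\beta_i$, the restriction along $e$, and $u_i$, twisted by $A\cJ^{-1}$. On $\Delta$ the map $t_2$ is the projection to $P$. So Lemma~\ref{Lm_flop} gives, over $Y^2\times P^a$,
$$
\kappa_1-\eta_a^{-1}\kappa_2=m\lambda_a\,\gamma\circ(\omega\otimes\id).
$$
Take the direct image to $Y^2$, evaluate on $v\boxtimes v\in\H^2(Y^2,\cL\boxtimes\cL)$, and integrate over $Y^2$. By the K\"unneth formula each $\kappa_i$ yields $\pm c(v)^2$, with a sign independent of $v$. The right hand side yields $\pm m\lambda_ab(v,v)$. So there are scalars $\mu_a$ with
$$
\mu_a\,c(v)^2=b(v,v)\quad\text{on } W^a,\ \text{for all } v .
$$

Choose $v$ with $b(v,v)\ne0$. If $W^a\ne0$, then $\mu_a\ne0$ and $c(v)$ is injective on $W^a$. As $W\ne0$, both $W^a$ and both $\mu_a$ are nonzero. Since $c(v)$ commutes with its square, $\mu_0=\mu_1$. Proposition~\ref{Pp_Clifford} is proved. $\square$

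\sssec{Proof of Theorems~\ref{Th_period} and \ref{Th_family}} After rescaling $c$, we get a homomorphism of graded algebras $\Cl(V)\to\End(W)$. The source is simple, and both sides have dimension $2^{\dim V}$ by Lemma~\ref{Lm_dim}. So it is an isomorphism, which proves Theorem~\ref{Th_period}.

The complex $\cF^d_E$ is a local system. For $d>0$ this is (L2). For $d=0$ it follows from Lemma~\ref{Lm_dim}, as $\RCov^0$ is a finite union of copies of $B\mu_2$. The definition of $\kappa$ makes sense for the universal covering over $\RCov^d$ and commutes with base change. It gives a map of local systems $c:\cV\to\END(\cF_E^d)$. The scalar $\lambda$ is locally constant, so we may rescale it to $1$. The resulting map $\Cl(\cV)\to\END(\cF^d_E)$ is an isomorphism on each fibre. $\square$

\section{Spinor local systems and their monodromy}
\label{Sect_monodromy}

\ssec{Splitting off $SQ_E$} Set $N_g=2^{2g-3}$.

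\begin{Lm}
\label{Lm_split}
For every $d\ge0$ there is a self-dual local system $\cR^d$ on $\RCov^d$ which is a spinor module for $\Cl(\cV^-)$. Its half-spin pieces are the eigenspaces $\cR^d_\pm$ of $\varepsilon$. For each $a$, the $\pm$-eigenspace of $\varepsilon$ in the contribution of $A^a$ to $\cF^d_E$ is isomorphic to $(\cR^d_\pm)^{\oplus N_g}$.
\end{Lm}
\begin{proof}
The constant algebra $\Cl(\cV^+)=\End(SQ_E)$ acts on $\cF^d_E$. Put
$$
\cR^d=\HOM_{\Cl(\cV^+)}(SQ_E,\cF^d_E),
$$
so that $\cF^d_E\iso SQ_E\otimes\cR^d$ as graded local systems. Let $z\in\Cl(\cV^+)$ be the grading operator of $SQ_E$. The commutant of $\Cl(\cV^+)$ in $\Cl(\cV)$ is generated by $z\cV^-$ and is isomorphic to $\Cl(\cV^-)$. By Theorem~\ref{Th_family}, $\cR^d$ is a spinor module for it.

The automorphism $\varepsilon$ acts on $Y$ as $\sigma$, hence on $\cV^\pm$ by $\pm1$. So on $\cF^d_E$ it commutes with $\cV^+$ and anticommutes with $\cV^-$. It therefore acts through $\cR^d$, where it is the grading operator up to sign. Each graded piece of $SQ_E$ has dimension $N_g$, which gives the last assertion.

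The local system $\cF_E^d$ is self-dual, by (L2) for $d>0$ and trivially for $d=0$. By the Krull--Schmidt theorem, $\cR^d_\pm$ are self-dual.
\end{proof}

\ssec{Irreducibility} The following argument is modelled on Katz's treatment of families of twists \cite{Ka}. We begin with a classical fact, and include its proof.

\begin{Lm}
\label{Lm_Lie}
Let $V$ be a nondegenerate quadratic space over $\Qlb$ with $\dim V>8$. Let $\fg\subset\so(V)$ be a Lie subalgebra that acts irreducibly and is generated by nilpotent elements of rank two. Then $\fg=\so(V)$.
\end{Lm}
\begin{proof}
The algebra $\fg$ is semisimple. Let $\lambda$ be the highest weight of $V$. The elements of $\fg$ of rank at most two form a nonzero closed invariant cone, which contains a line stable under the Borel subgroup. So for the highest root $\theta$ of some simple factor, the root vector has the form $v\wedge v'\in\wedge^2V=\so(V)$. The plane $\langle v,v'\rangle$ is stable under the Borel subgroup. We may thus take $v$ of weight $\lambda$ and $v'$ of weight $\lambda-\delta$, with $\delta$ a simple root. Hence
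$$
2\lambda=\theta+\delta .
$$

Suppose that $\delta$ and $\theta$ belong to different simple factors. Then $\delta$ is dominant, so $\fg=\fg_1\oplus\mathfrak{sl}_2$ and $V=V_1\otimes\Qlb^2$. A nilpotent element outside $\fg_1$ has rank at least $\dim V_1>2$. This contradicts the assumption on generators.

So $\fg$ is simple. Since $\theta+\delta$ is dominant, every neighbour of $\delta$ in the Dynkin diagram is adjacent to the affine node. Moreover, $\theta+\delta$ is divisible by two. Inspection of the diagrams leaves the vector representations of the orthogonal algebras, the representations of dimension $8$ of $\so_7$ and $\so_8$, and the representation of dimension $7$ of the exceptional algebra of rank two. Only the first case allows $\dim V>8$.
\end{proof}

\begin{Pp}
\label{Pp_monodromy}
For $d\ge2g+4$, the local systems $\cR^d_\pm$ are irreducible.
\end{Pp}
\begin{proof}
The stack $\RCov^d$ is connected. Fix $\cE$ of degree $-d/2$ and put $\Gamma=\H^0(X,\cE^{-2})$. Let $\Gamma^\circ\subset\Gamma$ be the preimage of $\RCov^d$. Let $\mathbf G\subset\on{O}(V^-)$ be the Zariski closure of the monodromy of $\cV^-$ on $\Gamma^\circ$, where $V^-$ is a fibre.

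\smallskip\noindent
{\bf Step 1.} The group $\mathbf G$ acts irreducibly. Let $T$ be the complement of the zero section in $\cE^2$. As $\cE^{-2}$ is very ample, $j:T\to\Gamma^*$ embeds $T$ as a punctured cone. Let $\chi$ be the local system of order two on $T$ defined by the squaring map from $\cE$. It is nontrivial on the fibres of $T\to X$. So $j_!(E\otimes\chi)[2]$ is clean at the vertex, and is an irreducible perverse sheaf.

Compute its Fourier transform by integrating first along the fibres of $T\to X$. This integral is a quadratic Gauss sum, equal to $\cE_0[-1]$ up to a constant line. So the Fourier transform restricts on $\Gamma^\circ$ to a shift of $\cV^-$, which is therefore irreducible. We also see that the scaling action of $\Gm$ on $\Gamma^\circ$ has monodromy $\pm1$.

\smallskip\noindent
{\bf Step 2.} Since $d\ge2g+3$, sections with a triple zero or with two double zeros have codimension at least two in $\Gamma$. So at a generic point of $\Gamma-\Gamma^\circ$ the spectral curve $Y_0$ has a single ordinary node, over some point $x$. The pull-back of $E$ is lisse on the whole family. By \cite[Expos\'e~XV]{SGA7}, the nearby smooth fibre $Y$ has an exact sequence
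$$
\H^1(Y_0,\phi^*E)\to\H^1(Y,\phi^*E)\to E_x,
$$
and inertia acts trivially on the outer terms. Thus each element of inertia acts on $V^-$ as $1+n$, with $n^2=0$ and $n$ of rank at most two. Here $n=\log(1+n)$ lies in $\so(V^-)$, so its rank is $0$ or $2$.

Let $\mathbf G_1$ be the closed normal subgroup of $\mathbf G$ generated by all these inertia groups. It is connected, and its Lie algebra is generated by the elements $n$. Modulo $\pm\mathbf G_1$, the monodromy representation descends to $\Gamma^\circ/\Gm$. By purity of the branch locus it extends to the projective space of $\Gamma$, so it is trivial. Hence $\mathbf G\subset\pm\mathbf G_1$, and $\mathbf G_1$ acts irreducibly. By Lemma~\ref{Lm_Lie}, $\mathbf G=\SO(V^-)$.

\smallskip\noindent
{\bf Step 3.} An element of $\pi_1(\Gamma^\circ)$ acts on the fibre of $\cR^d$ by an even element of $\Cl(V^-)$, which induces its action on $V^-$ by conjugation. By Step 2, these elements and the scalars generate a Zariski dense subgroup of $\on{GSpin}(V^-)$. The half-spin representations are irreducible under such a subgroup.
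\end{proof}

\section{Fourier coefficients of the theta-lift}
\label{Sect_Fourier}

In this section we prove Proposition~\ref{Pp_IC}.

\ssec{A recursion}

\sssec{} Define $\iota:X\times\cS_B\to\cS_B$ by $(x,\cE,s_2)\mapsto(\cE(-x),s_2)$. The map $\iota'=(\pr_1,\iota)$ is a closed immersion of $X\times\cS_B$ into itself. Its image is the locus where $s_2$ vanishes at $x$ to order at least two. For $K\in\D(\cS_B)$ define three complexes on $X\times\cS_B$:
$$
T_1K=\iota^*K,\qquad T_2K=\cE_0\otimes\pr_2^*K[1],\qquad T_3K=\iota'_!\pr_2^*K .
$$
Say that a complex $Q$ on $X\times\cS_B$ is \emph{of type $K$} if there are distinguished triangles
$$
T_1K\to Q\to Q',\qquad T_2K\to Q'\to T_3K .
$$

\begin{Lm}
\label{Lm_H_side}
The complex $E\boxtimes\cW$ is of type $\cW$.
\end{Lm}
\begin{proof}
Work over $X\times\cS^d_B$. Let $\cM''$ classify $(x,U\subset U')\in\cH$ together with $(U,\cE,s)\in\cM^d$. By (A1) and (L1), $E\boxtimes\cW$ is the direct image with compact support of $h'^*A[d/2-2g+3]$ from $\cM''$.

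Let $\cM'$ be the base change of $\cM^{d+2}$ by $\iota$. It classifies $x,U',\cE$ and $s:\cE(-x)\to\END_0(U')$ such that $s^2$ is regular on $\cE^2$. Forgetting $U$ gives a proper map $r:\cM''\to\cM'$. Its fibre consists of the $s$-stable bundles $U$ strictly between $U'(-x)$ and $U'$. To describe it, trivialize $\cE$ near $x$ and let $z$ be a local coordinate. There are three cases.

If $s$ has a pole on $U'$, then $zs$ is nonzero and nilpotent at $x$. The only such $U$ is $zsU'+zU'$. If $s$ is regular on $U'$ and $s(x)\ne0$, the fibre is the set of eigenlines of $s(x)$, that is, the fibre of the spectral curve over $x$. If $s(x)=0$, the fibre is $\PP^1$.

So the cone of $\Qlb\to r_*\Qlb$ has two cohomology sheaves. In degree $0$ it is $\cE_0$ on the closed substack $X\times\cM^d$, where $s$ is regular. In degree $2$ it is $\Qlb$ on the closed substack $X\times\cM^{d-2}$, where $s(x)=0$. Tensor with $h'^*A[d/2-2g+3]$ and push forward. By (L1), the three terms become $T_1\cW$, $T_2\cW$ and $T_3\cW$.
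\end{proof}

\begin{Lm}
\label{Lm_stalks}
i) If $s_2\ne0$ and $\div(s_2)=\sum m_xx$, the stalk of $\cW$ at $(\cE,s_2)$ lies in degrees at most $\sum\lfloor m_x/4\rfloor$.

\noindent
ii) The stalks of $\cW$ on the zero section vanish.

\noindent
iii) $F_G(A)$ vanishes outside the open substack $\cU_0$ of finite type where every line subbundle of $M$ has degree at most $2g-2$.
\end{Lm}
\begin{proof}
i) If the divisor is reduced, apply Theorem~\ref{Th_family}. Otherwise choose $x$ with $m_x\ge2$, and argue by induction on $d$. Write $\cW_i$ for the stalk at $(\cE(ix),s_2)$. Lemma~\ref{Lm_H_side} at the point $(x,\cE(x),s_2)$ gives a triangle
$$
\cW_0\to E_x\otimes\cW_1\to Q' .
$$
Here $Q'$ is $\cW_1[1]$ if $m_x=2$, zero if $m_x=3$, and $\cW_2$ if $m_x\ge4$. The bound follows in each case.

\smallskip\noindent
ii) First, $\RG_c(\Bun_H,A)=0$. Indeed, $\cH$ is also a conic bundle over $X\times\Bun_H$ via $(x,U')$. So $\alpha$ shows that $E\otimes\RG_c(\Bun_H,A)$ is an extension of two constant complexes on $X$. This forces it to vanish, as $E$ is irreducible of rank two.

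Suppose $\deg\cE\gg0$. Then every $s:\cE\to\END_0(U)$ is zero for $U$ in the finite type open substack of (A1). So the stalk at $(\cE,0)$ is a shift of $\RG_c(\Bun_H,A)=0$. By Lemma~\ref{Lm_H_side}, vanishing at $(\cE(x),0)$ and at $(\cE,0)$ implies vanishing at $(\cE(-x),0)$. We conclude by descending induction on $\deg\cE$.

\smallskip\noindent
iii) If $\deg\cE>0$, then $s_2=0$. So $\cW$ vanishes on $\cS^d_B$ for $d<0$, and $\tilde\nu_B^*F_G(A)$ vanishes on $\Bun^d_B$ for $d<0$.
\end{proof}

\ssec{Duality}

\begin{Pp}
\label{Pp_duality}
Let $d>4g-4$. On the complement of the zero section in $\cS^d_B$, the complex $\cW[d]$ is bounded, and is Verdier self-dual locally in the \'etale topology.
\end{Pp}
\begin{proof}
We truncate the Hitchin fibration, in the spirit of \cite{CL}. The complement of the zero section is a Deligne--Mumford stack. It is covered by \'etale maps from schemes $S$ with the following property: there is $x_0\in X$ with $s_2(x_0)\ne0$ on $S$, and the spectral curve has a section $y_0$ over $S\times x_0$. Fix such an $S$. The spectral curves over $S$ are reduced and connected. By the spectral correspondence \cite{Sch}, $\cM_S$ is the quotient by $\Pic X$ of the stack of their rank one torsion free sheaves.

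\smallskip\noindent
{\bf Step 1.} For a line subbundle $N\subset U$ put $n(N)=2\deg N-\deg U$. If $s_2$ is not a square, $U$ has no $s$-stable line subbundle. If $s_2=a^2$ with $a:\cE\to\cO$, choose the sign of $a$ so that $a(x_0)=y_0$. Then there are exactly two $s$-stable line subbundles $N_\pm$, with eigenvalues $\pm a$. They satisfy $n(N_+)+n(N_-)\le0$. Let $\cM^{st}\subset\cM_S$ consist of the points where either $s_2$ is not a square, or
$$
n(N_+)\le0\quad\text{and}\quad n(N_-)<0 .
$$

Fix $\deg U\in\{0,1\}$. As a polarization take the pull-back of a rank two bundle $F$ on $X$ with $\chi(U\otimes F)=0$. Then $\chi((U/N)\otimes F)=-n(N)$, so our condition is $y_0$-quasistability in the sense of Esteves. By \cite[Theorem~A]{Es}, this condition is open, and quasistable sheaves are simple and form an algebraic space proper over $S$. The corresponding part of $\cM^{st}$ is the quotient of this space by the Jacobian of $X$. The stabilizers are killed by $2$. So $\cM^{st}$ is a Deligne--Mumford stack, proper over $S$.

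\smallskip\noindent
{\bf Step 2.} The complement of $\cM^{st}$ contributes zero to $\cW$. It suffices to check this over a point $s_2=a^2$ of $S$. There the complement is stratified by the loci $n(N_+)=n$ for $n>0$ and $n(N_-)=n$ for $n\ge0$. The sheaf $\gq^*A$ vanishes on all but finitely many of them.

Such a stratum maps to the stack of Borel reductions $N\subset U$ with $n(N)=n$. Its fibre consists of the traceless $s$ that act on $N$ by the prescribed eigenvalue $\pm a$. Put $L=\HOM(U/N,N)$, of degree $n\ge0$. Since $d/2>2g-2$, we have $\H^1(X,L\otimes\cE^{-1})=0$. So the stratum is an affine bundle over the stack of reductions, with fibres torsors under $\H^0(X,L\otimes\cE^{-1})$. The cohomology with compact support of $\gq^*A$ on it vanishes by cuspidality.

\smallskip\noindent
{\bf Step 3.} Let $(U,\cE,s)$ be a point of $\cM^{st}$, and put $\fg_U=\END_0(U)$. We claim that for every nonzero $\xi\in\H^0(X,\fg_U\otimes\cE\otimes\Omega)$, the element $[s,\xi]$ is not nilpotent, and in particular is not zero.

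Indeed, $\det\xi$ is a section of $\cE^2\otimes\Omega^2$, which has negative degree. So $\xi$ is nilpotent. Let $N$ be its kernel. If $[s,\xi]$ is nilpotent, a computation in $\mathfrak{sl}_2$ shows that $s$ preserves $N$. Now $\xi$ is a nonzero section of $\HOM(U/N,N)\otimes\cE\otimes\Omega$. Hence $n(N)\ge d/2-(2g-2)>0$, which is impossible on $\cM^{st}$.

Deformations of $(U,s)$ with $\cE$ fixed are governed by the complex
$$
\on{ad}s:\fg_U\to\fg_U\otimes\cE^{-1}.
$$
The map $\xi\mapsto[s,\xi]$ is, up to sign, the Serre dual of the map it induces on $\H^1$. Its kernel is dual to the obstruction space. Its image is the annihilator of the image of the tangent space in $\H^1(X,\fg_U)$. So the claim shows that $\cM^{st}$ is smooth, and that no nonzero nilpotent covector pulls back to zero under $\gq$. By Riemann--Roch, $\dimrel(\gq)=3d/2-2g+2$ on $\cM^{st}$.

By (A3), $\gq^*A[3d/2-2g+2]$ is self-dual on $\cM^{st}$. By (L1) and Step 2, its direct image to $S$ is $\cW[d]$. By Step 1, this direct image is bounded and self-dual.
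\end{proof}

\sssec{Proof of Proposition~\ref{Pp_IC}} For $d>4g-4$ the stack $\cS^d_B$ is a vector bundle over a component of $\Bun_1$, and is smooth of dimension $d$. The locus where $s_2\ne0$ has exactly $r$ distinct zeros has dimension $r$. If their multiplicities $m_x$ are not all equal to one, then
$$
\sum\lfloor m_x/4\rfloor<\sum(m_x-1)=d-r .
$$
By Lemma~\ref{Lm_stalks} i), $\cW[d]$ satisfies the strict support condition at such points. By Proposition~\ref{Pp_duality}, so does its dual. This proves the assertion off the zero section $i$.

We have $i^*\cW=0$ by Lemma~\ref{Lm_stalks} ii). It remains to show $i^!\cW=0$. The automorphisms of $\cE$ make $\cW$ equivariant for the scaling action of weight two. By the contraction principle, $i^!\cW$ is the direct image with compact support of $\cW$ to $\Bun_1$. By Fourier inversion this is, up to shift, the restriction of $F_G(A)$ to the split extensions $M=(\cE\otimes\Omega)\oplus\cE^{-1}$. Since $\deg\cE^{-1}>2g-2$, it vanishes by Lemma~\ref{Lm_stalks} iii). $\square$

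\section{Proof of Theorem~\ref{Th_main}}
\label{Sect_end}

\ssec{The decomposition of the theta-lift}

\sssec{}
\label{Sect_descent}
For $d>4g-4$ the map $\Bun^d_B\to\Bun_G$ is smooth. So the functor $\Wh(\cdot)[d]$ with values in $\D(\cS^d_B)$ is exact for the perverse t-structures. It also commutes with Verdier duality. Indeed, replacing $\psi$ by $\psi^{-1}$ amounts to the automorphism $s_2\mapsto-s_2$, which is isomorphic to the identity of $\cS_B$ by means of $\sqrt{-1}\in\Aut(\cE)$.

Let $\cU\subset\Bun_G$ be an open substack of finite type, and let $d$ be large with respect to $\cU$. The fibre of $\Bun^d_B$ over $M\in\cU$ is a nonempty open substack of the vector bundle with fibre $\Hom(\cE\otimes\Omega,M)$ over a component of $\Bun_1$. In particular, it is connected. The gerbe $\Bunt_G$ is trivialized over $\Bun_B$ by $\tilde\nu_B$. By \cite[4.2.5--4.2.6]{BBD}, over $\cU$ the shifted pull-back by $\tilde\nu_B$ is fully faithful on genuine perverse sheaves, and its image is stable under subquotients. The same holds after taking the product with $X$.

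\sssec{Proof of i)} Let $\cG^{a,\pm}$ be the summand of $F_G(A^a)$ on which $\bar\epsilon$ acts by $\pm1$. Let $\cU\supset\cU_0$ be open of finite type, and take $d$ large. Combine Proposition~\ref{Pp_IC}, Lemma~\ref{Lm_split}, Proposition~\ref{Pp_monodromy} and (L3). They show that $\Wh(\cG^{a,\pm})[d]$ is a sum of $N_g$ copies of one irreducible self-dual perverse sheaf, which does not depend on $a$.

By Section~\ref{Sect_descent}, the restriction of $\cG^{a,\pm}$ to $\cU$ is then a sum of $N_g$ copies of a self-dual perverse sheaf $\cF^\pm_\cU$, independent of $a$, which is irreducible or zero. It is not zero, because $\cG^{a,\pm}\ne0$ vanishes outside $\cU_0$.

Let $\cF^\pm$ be the extension by zero of $\cF^\pm_{\cU_0}$. Then $\cG^{a,\pm}\iso(\cF^\pm)^{\oplus N_g}$. The restriction of $\cF^\pm$ to any $\cU\supset\cU_0$ as above is therefore $\cF^\pm_\cU$. So $\cF^\pm$ is an irreducible self-dual perverse sheaf. Its constant term vanishes by Lemma~\ref{Lm_stalks} ii). Since $\dim SQ_E=2N_g$, part i) follows. $\square$

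\sssec{Proof of iii) and iv)} By i) and Lemma~\ref{Lm_split}, for every $d\ge0$,
$$
(\cS_E^d)^{\oplus2N_g}\iso\cF^d_E\iso(\cR^d)^{\oplus2N_g}.
$$
So $\cS^d_E$ is a local system, and $\cS_E^d\iso\cR^d$ by the Krull--Schmidt theorem. It is thus a self-dual spinor module, and
$$
(\cS^d_E)^{\otimes2}\iso\END(\cS^d_E)\iso\Cl(\cV^-)\iso CL^d_E .
$$
At the split covering, the fibre of $\cV^-$ is $\H^1(X,E)$. This proves iii). Part iv) follows from i) and Proposition~\ref{Pp_IC}. $\square$

\ssec{The Hecke property}

\sssec{} We recall the functor $\H_G$ from \cite[Sections~8--9]{Ly1} and \cite[Section~1.4]{Ly3}. Consider $x\in X$ and $M,M'\in\Bun_G$, identified over $X-x$, such that $l=M'/(M\cap M')$ has length one. The symplectic form and the residue identify $M/(M\cap M')$ with $l^{-1}$. So
$$
\det\RG(X,M')\iso\det\RG(X,M)\otimes l^2,
$$
and a square root $\cB$ for $M$ gives a square root $\cB\otimes l$ for $M'$. The complex $\H_G(\cG)$ is obtained by integrating $\cG(M',\cB\otimes l)[2]$ with compact support over the surface of all such $M'$.

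The kernel of this functor is a clean self-dual perverse sheaf on the closure of the surface. So $\H_G(\cdot)[1]$ commutes with Verdier duality. Since $-1$ acts on $l$ by $-1$, the functor $\H_G$ reverses the grading by $\bar\epsilon$. We apply $\Wh$ to complexes on $X\times\Bunt_G$ relatively over $X$.

\begin{Lm}
\label{Lm_G_side}
For a genuine complex $\cG$ bounded on substacks of finite type, $\Wh(\H_G\cG)$ is of type $\Wh(\cG)$.
\end{Lm}
\begin{proof}
Consider the stack of $x$, an extension (\ref{eq_ext}) and $M'$ as above. Put $N=\cE\otimes\Omega$, and let $N'$ be the line subbundle of $M'$ generically equal to $N$. In a local basis $e,f$ of $M$ with $N=\langle e\rangle$, and a local coordinate $z$, there are three strata:

\smallskip
(1) $M'=\langle ze,\ z^{-1}(f+ue)\rangle$ with $u\in\cO/z^2$, and $N'=N(-x)$;

(2) $M'=\langle e,\ f+\beta z^{-1}e\rangle$ with $\beta\ne0$, and $N'=N$;

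(3) $M'=\langle z^{-1}e,\ zf\rangle$, and $N'=N(x)$.

\smallskip\noindent
The first is open and the third is closed. This gives the two triangles, and we compute their terms using (\ref{eq_stalk}).

On (1) we have $l=N_x^{-1}$, and on (3) we have $l=N(x)_x$. In both cases $\det\RG(X,N)\otimes l=\det\RG(X,N')$. This is compatible with the squares up to a universal sign, because Serre duality is compatible with residues. So on these strata the map to $\Bunt_G$ is $\tilde\nu_B$ applied to $N'\subset M'$.

Over $(x,\cE)$, stratum (1) is identified with $\Ext_{\cE(-x)}$. The extension $M$ is the push-out of $M'$ along $\cE^2\otimes\Omega(-2x)\to\cE^2\otimes\Omega$. The transpose of this push-out is $\iota$, so (1) contributes $T_1\Wh(\cG)$.

On (3), the extension $M'$ is the image of $M$ under $\Ext_\cE\to\Ext_{\cE(x)}$. This map is a torsor under a vector bundle of rank two. The integral of $s_2^*\cL_\psi$ along its fibres vanishes unless $s_2$ has a zero of order at least two at $x$. In that case it has rank one and lies in degree $4$. So (3) contributes $T_3\Wh(\cG)$.

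On (2), $\beta$ is a nonzero vector of $(\cE^2\otimes\Omega(x))_x=\cE^2_x$. The extension $M'$ is the sum of $M$ and the image of $\beta$ in $\Ext_\cE$. Here $l=\cE_x$. The two extensions identify $\det\RG(X,M')$ with $\det\RG(X,M)$, and so trivialize $l^2$. This trivialization is natural under the local automorphisms of the data, so it is a constant multiple of $\beta$. Hence the pull-back of $\cG$ is $\tilde\nu_B^*\cG$ at $M'$, tensored with the Kummer sheaf of square roots of $\beta$. The integral over $\beta$ is the quadratic Gauss sum $\cE_0[-1]$. With the shift by $2$, stratum (2) contributes $T_2\Wh(\cG)$.
\end{proof}

\begin{Pp}
\label{Pp_Hecke}
One has $\H_G(F_G(A))\iso E\boxtimes F_G(A)$.
\end{Pp}
\begin{proof}
Let $d>4g-4$, and put $Q=\Wh(\H_GF_G(A))$ on $X\times\cS^d_B$. By part i), $Q[d+1]$ is self-dual. By Lemma~\ref{Lm_G_side}, $Q$ is of type $\cW$. Let $O\subset X\times\RCov^d$ be the open substack where $s_2(x)\ne0$.

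\smallskip\noindent
{\bf Step 1.} Over $O$ we have $T_3\cW=0$, and $\cW$ is a local system. Lemma~\ref{Lm_H_side} shows that $\iota^*\cW$ is a local system on $O$, with an exact sequence
\begin{equation}
\label{eq_seq}
0\to\cE_0\otimes\cW\to\iota^*\cW\to E\boxtimes\cW\to0 .
\end{equation}
On the other hand, $Q|_O$ is the cone of a map of local systems $f:\cE_0\otimes\cW\to\iota^*\cW$. Self-duality forces $f$ to be injective.

The composite of $f$ with the projection in (\ref{eq_seq}) is zero. Indeed, on each fibre $X-D$ of $O\to\RCov^d$, its source is a sum of rank one local systems, and its target is a sum of copies of the irreducible $E|_{X-D}$. By equality of ranks, the image of $f$ is the subsheaf in (\ref{eq_seq}). So $Q|_O\iso E\boxtimes\cW$.

\smallskip\noindent
{\bf Step 2.} By Lemma~\ref{Lm_stalks}, $Q$ vanishes where $s_2=0$. At a point $(x,\cE,s_2)$ with $\div(s_2)=\sum m_yy$, its stalk lies in degrees at most
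$$
\lfloor(m_x+2)/4\rfloor+\sum_{y\ne x}\lfloor m_y/4\rfloor .
$$
The locus of points with these multiplicities has codimension $m_x+\sum(m_y-1)$, the sum being over the zeros $y\ne x$. Outside $O$ this codimension is strictly larger than the bound. As $Q[d+1]$ is self-dual, it is the intermediate extension from $O$. By Proposition~\ref{Pp_IC}, so is $E\boxtimes\cW[d+1]$. Hence $Q\iso E\boxtimes\cW$.

Both sides of the proposition vanish outside $X\times\cU$, for some open $\cU$ of finite type. Take $d$ large with respect to $\cU$, and apply Section~\ref{Sect_descent}.
\end{proof}

\sssec{Proof of ii)} By Proposition~\ref{Pp_Hecke} and part i),
$$
\H_G(\cF^\pm)^{\oplus2N_g}\iso(E\boxtimes\cF^\mp)^{\oplus2N_g}.
$$
Since $E\boxtimes\cF^\mp[1]$ is an irreducible perverse sheaf, we get $\H_G(\cF^\pm)\iso E\boxtimes\cF^\mp$. Fix such isomorphisms and put $\cF=\cF^+\oplus\cF^-$.

It remains to extend them to isomorphisms $\H_R(\cF)\iso R_E\boxtimes\cF$ for all $R\in\Rep(\SL_2)$, natural in $R$ and compatible with tensor products. Iteration defines them for the tensor powers of the standard representation $\on{St}$. Every representation is a direct summand of a sum of such powers. The morphisms between these powers are generated by
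$$
\on{ev}:\on{St}^{\otimes2}\to\Qlb,\qquad\on{coev}:\Qlb\to\on{St}^{\otimes2}.
$$
So it suffices to check naturality for these two maps.

By irreducibility of $E$ and $\cF^\pm$, they act on $\cF^\pm$ as $\lambda_\pm\on{ev}_E$ and $\mu_\pm\on{coev}_E$, for some scalars $\lambda_\pm,\mu_\pm$. The composite $\on{ev}\circ\on{coev}$ is a nonzero scalar, so $\lambda_\pm\mu_\pm=1$. The zigzag identity gives $\lambda_\pm\mu_\mp=1$, because $\H_G$ interchanges the two signs. Hence $\lambda_+=\lambda_-$. After rescaling one of the two chosen isomorphisms, all four scalars equal $1$.

Finally, iteration gives the eigen-isomorphisms over $X^n$. Their compatibility with permutations is an equality of maps between external products of local systems with $\cF$. It can be checked on the main diagonal, where it is a case of the naturality just proved. Theorem~\ref{Th_main} is proved. $\square$

\end{document}
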